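# Stochastic Exp-Concave Optimization in Linear Time per Sample: Low-Rank Proximal Steps and Certificates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the expectation of a Lipschitz exp-concave loss, plus a convex term with bounded domain, in dimension $d$. With the loss and domain parameters fixed, we reach accuracy $\varepsilon$ with probability $1-\delta$ in one pass over $O((d\log(1/\varepsilon)+\log(1/\delta))/\varepsilon)$ samples, using $O(d)$ arithmetic operations per sample. This answers the linear-time question posed by Koren at COLT 2013. It lowers the best known total cost at this sample size from $\widetilde O(d^3/\varepsilon)$, which was conjectured to be optimal, to $\widetilde O(d^2/\varepsilon)$. The method weights minibatch gradients by a projection onto a face of a cube in a metric of type "identity plus low rank". As in the proximal calculus of Becker, Fadili and Ochs, this projection is equivalent to a piecewise affine equation, which we solve exactly by rank-one updates. Neither smoothness nor fast matrix multiplication is needed. If samples may be reused, $O((d+\log(1/\delta))/\varepsilon)$ of them suffice at the same total cost.

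**Key words.** exp-concavity, stochastic optimization, proximal calculus, variable metric, accuracy certificate.

**AMS subject classifications.** 90C15, 90C25, 90C53, 68Q32.

## 1. Introduction

The losses used in regression, classification and portfolio selection are often exp-concave. For such losses, about $d/\varepsilon$ samples determine a solution of accuracy $\varepsilon$, whereas general convex losses need $1/\varepsilon^2$. The known general algorithms pay for this saving in arithmetic. Stochastic gradient descent spends $O(d)$ operations on a sample, but has the slow rate. The online Newton step has the fast rate, but updates a $d\times d$ matrix for every sample and projects in the associated metric, at a total cost of $\widetilde O(d^4/\varepsilon)$.

Koren [15] asked whether the fast rate is attainable with linear time per iteration, and, failing that, whether $d^4/\varepsilon$ can be improved at all. Mhammedi and Gatmiry [22] answered the second question with a cost of $\widetilde O(d^3/\varepsilon)$. They conjectured that this is the best possible among bounds proportional to $1/\varepsilon$. Wang, Zhao and Zhou [27] recently reached the same cost with a simpler method and also argued that it is unlikely to be improved.

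We answer the first question affirmatively, and thereby disprove the conjecture.

### 1.1. Problem statement

We work in Euclidean $\mathbb R^d$. For a proper lower semicontinuous (lsc) convex function $h$ and a positive definite matrix $V$, let
$$\operatorname{prox}^V_h(y)=\operatorname*{argmin}_x\ h(x)+\tfrac12\langle x-y,V(x-y)\rangle ,$$
with the superscript omitted if $V=\mathrm{Id}$. The indicator function of a set $Q$ is $\iota_Q$, and $\operatorname{proj}_Q$ is the Euclidean projector onto $Q$. We write $t_+=\max\{t,0\}$. The notation $O$ hides absolute constants, unless parameters are declared fixed, and $\widetilde O$ also hides logarithms.

Given independent copies of a random element $Z$, we want to solve
$$\min_{x\in\mathbb R^d}\ F(x):=f(x)+h(x),\qquad f(x):=\mathbb E\,\ell(x,Z), \tag{P}$$
under the following standing assumptions.

- **(A1)** The function $h$ is proper, lsc and convex, and $X:=\operatorname{dom}h$ lies in the ball of radius $R$ about the origin.
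- **(A2)** For every $z$, the loss $\ell(\cdot,z)$ is $\alpha$-exp-concave on $X$. That is, $e^{-\alpha\ell(\cdot,z)}$ is concave on $X$.
- **(A3)** For $x\in X$, an oracle returns a vector $g(x,z)$ with $\|g(x,z)\|\le G$ and $\ell(u,z)\ge\ell(x,z)+\langle g(x,z),u-x\rangle$ for all $u\in X$.

The maps $\ell$ and $g$ are measurable, and $\ell(x,Z)$ is integrable. By (A3), $f$ is convex and Lipschitz on $X$, so (P) has a minimizer $x^\star$. An *$\varepsilon$-solution* is a point $x$ with $F(x)\le F(x^\star)+\varepsilon$. Throughout, $\delta\in(0,1)$ and
$$\gamma:=\min\{\alpha,\ 1/(2GR)\}.$$

We count exact arithmetic operations, comparisons and square roots. Calls to $g$ and to the Euclidean operator $\operatorname{prox}_{\kappa h}$, $\kappa>0$, are counted separately. In the first two examples below, each call costs $O(d)$.

**Example 1.1 (Sparse least squares).** Let $z=(\zeta,t)$ with $\|\zeta\|\le1$ and $|t|\le1$. Take $\ell(x,z)=(\langle\zeta,x\rangle-t)^2$ and $h=\lambda\|\cdot\|_1+\iota_{\{\|x\|\le1\}}$. Then $\alpha=1/8$, $G=4$ and $R=1$.

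**Example 1.2 (Logistic regression).** With the same data, take $\ell(x,z)=\ln(1+e^{-t\langle\zeta,x\rangle})$ on the ball of radius $R$. Then $\alpha=e^{-R}$ and $G=1$.

**Example 1.3 (Portfolios and mixture weights).** Take $\ell(x,z)=-\ln\langle z,x\rangle$, with $x$ and $z$ in the probability simplex. For $\varepsilon\le1$, imposing $x_i\ge\varepsilon/(2d)$ raises the optimal value by at most $-\ln(1-\varepsilon/2)\le\varepsilon$. On the restricted set, $\alpha=R=1$ and $G=2d/\varepsilon$.

### 1.2. Contributions

Our main result, Theorem 4.3, finds an $\varepsilon$-solution with probability $1-\delta$ using
$$O\!\left(\frac{d\ln(2+GR/\varepsilon)+\ln(1/\delta)}{\gamma\varepsilon}\right)$$
samples, one subgradient per sample, and $O(d)$ operations per sample. No values of the loss are used.

Two further results accompany it. Theorem 4.2 makes the dependence on $G$ and $R$ only logarithmic, at the price of an additive $\widetilde O(d^3)$ operations. This covers Example 1.3. Theorem 5.2 removes the logarithm from the sample size when samples can be reused.

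The computation shares its low-rank structure with the calculus of Becker, Fadili and Ochs [4], who study deterministic quasi-Newton splitting. They show that a proximal map in a low-rank modification of a simple metric reduces to a low-dimensional equation. For separable piecewise affine maps and rank one, they solve that equation exactly through its breakpoints. Our *weights of past gradients* admit the same reduction, with the root of the equation as the next iterate. The weights then form an accuracy certificate which tolerates erroneous gradients (Theorem 3.4).

### 1.3. Paper organization

Section 2 presents the algorithm and the literature. Section 3 develops the deterministic calculus and the certificate. Sections 4 and 5 treat the one-pass and multi-pass settings, and Section 6 compares complexities. The proofs are collected in the appendices.

## 2. A stochastic variable metric splitting method

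### 2.1. The algorithm

The method performs $K=\widetilde O(d)$ iterations, each on a batch of $b=\widetilde O(1/\varepsilon)$ samples. An iteration spends $\widetilde O(d^2)$ amortized operations on linear algebra. When $\varepsilon$ is sufficiently below $1/d$, this is no more than the cost of reading the batch.

> **Algorithm 1. Minibatch variable metric splitting for (P).**
>
> **Require:** integers $K,b$ and scalars $\kappa,\sigma>0$.
>
> 1. Set $y_1=0$, $H=\mathrm{Id}$ and $S=\emptyset$.
> 2. For $k=1,\dots,K$:
>    - Set $x_k=\operatorname{prox}_{\kappa h}(\sigma y_k)$ and $s_k=(\sigma y_k-x_k)/\kappa$.
>    - Let $g_k$ be the average of $g(x_k,Z)$ over $b$ fresh samples.
>    - Set $a_k=(2\sigma/\varepsilon)(g_k+s_k)$.
>    - Call Algorithm 2 on $a_k$. It returns $y_{k+1}$ and $\theta_k$, and updates $H$, $S$ and $r_1,\dots,r_k$.
> 3. With the final multipliers $r_k$, set $w_k=\theta_kr_k$. Return $\bar x=\sum_kw_kx_k\big/\sum_kw_k$.

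**Remark 2.1.** Since $s_k\in\partial h(x_k)$, the vector $g_k+s_k$ is a sampled version of Robinson's normal map [25]. The plain update $\sigma y_{k+1}=\sigma y_k-\kappa(g_k+s_k)$ would be stochastic forward–backward splitting. We replace it by a variable metric update. The proximal step on $h$ stays Euclidean.

### 2.2. Relation to prior work

*Online second-order methods.* The online Newton step is due to Hazan, Agarwal and Kale [13]. Its high-probability conversions to the stochastic setting are in [19, 21]. The methods of [22, 27] remove most of the projection cost, using domain conversions that go back to [9], but still spend at least $d^2$ operations per sample. Sketching [18] is cheaper, but gives logarithmic regret only under spectral assumptions. Bach and Moulines [2] obtain fast rates in linear time for least squares and logistic regression, under assumptions specific to those models.

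*Cutting planes and certificates.* Our method can be viewed as a localization scheme with soft cuts. Minibatched cutting-plane methods appear in [12, 20], with batches of order $\varepsilon^{-2}$. Marsden, O'Carroll, Sidford and Zhang [20] exploit the fact that only the noise along the direction to a minimizer matters. We show that exp-concavity controls the harmful side of this noise with batches of order $\varepsilon^{-1}$. Such batches could also be supplied to the solvers of [14, 17]. That route involves a union bound over cuts, a final selection stage and fast matrix multiplication, all of which our construction avoids. Accuracy certificates were formalized in [23] and extended to inexact oracles in [11].

*Path following.* Algorithm 2 resembles the breakpoint search of [4] and borrows from incremental support vector training [8], which follows box-constrained multipliers by rank-one updates. Freezing a coordinate permanently when it reaches the boundary is a device from discrepancy theory [3]. Our determinant count is related to those in [1, 13].

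*Empirical risk minimization.* The rate $d/n$ for $n$ samples is known in expectation for smooth losses [16]. Mehta [21] obtains a high-probability bound for Lipschitz exp-concave losses, with an extra logarithm. Puchkin and Zhivotovskiy [24] remove the logarithm under a stronger geometric assumption and leave the general Lipschitz case open. Proposition 5.1 treats that case. Its proof splits the loss into a linear part and a Bregman remainder, as in [7].

## 3. Proximal calculus for the weights

This section is deterministic. The vectors $a_1,a_2,\dots$ are arbitrary and may depend on the preceding iterates.

### 3.1. Preliminaries

Our iterates can be interpreted through the following instance of the reduction in [4, Theorem 3.4], after a change of variables. No rank condition on $U$ is needed.

**Lemma 3.1.** *Let $Q$ be a nonempty face of $[0,2]^m$, and let $U\in\mathbb R^{m\times d}$, $c\in\mathbb R^m$, $a\in\mathbb R^d$ and $\tau\in\mathbb R$. Put $V=\mathrm{Id}+UU^\top$. The equation*
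$$y+\tau a+U^\top\operatorname{proj}_Q(c+Uy)=0 \tag{3.1}$$
*has a unique solution $y\in\mathbb R^d$, and*
$$\operatorname{prox}^V_{\iota_Q}\big(V^{-1}(c-\tau Ua)\big)=\operatorname{proj}_Q(c+Uy).$$

See Appendix B.1 for the proof.

At iteration $k$, the rows of $U$ are the vectors $v_i=\theta_ia_i$ for $i<k$, where $\theta_i\in(0,1]$, and $c_i=1-\langle v_i,y_i\rangle$. Indices in $S$ are *free*. The others are *frozen* at $0$ or $2$, which specifies the face $Q$. For an index set $J$, put
$$B_J:=\mathrm{Id}+\sum_{i\in J}v_iv_i^\top .$$

**Definition 3.2.** The state $(y,r,S,H)$ is *consistent at $\tau$*, for the vector $a$, if $H=B_S^{-1}$ and
$$y+\tau a+\sum_i r_iv_i=0, \tag{3.2}$$
$$r_i=1+\langle v_i,y-y_i\rangle\in[0,2]\quad(i\in S),\qquad r_i\in\{0,2\}\quad(i\notin S). \tag{3.3}$$
Here $i$ ranges over the indices inserted so far.

In a consistent state, $y$ is the root of (3.1), and $r$ is the proximal point in Lemma 3.1.

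### 3.2. Inserting a rank-one term

To insert $a=a_k$, we increase $\tau$ from zero and follow the piecewise affine root $y(\tau)$. Let $p(\tau)=\langle a,y_k-y(\tau)\rangle$. We stop at the solution of the scalar equation
$$\tau=\chi(p(\tau)),\qquad \chi(p):=\begin{cases}1-p,&0\le p\le1/2,\\ 1/(4p),&p>1/2.\end{cases} \tag{3.4}$$
The function $\chi$ is positive, continuous and decreasing. On each affine piece, solving (3.4) amounts to solving a linear or a quadratic equation.

> **Algorithm 2. Sub-routine inserting $a=a_k$.**
>
> 1. Set $y=y_k$ and $\tau=p=0$.
> 2. Repeat the following *pass*.
>    - Set $q=Ha$ and $\mu=\langle a,q\rangle$.
>    - Let $t_0>0$ solve $\tau+t_0=\chi(p+t_0\mu)$.
>    - Let $t_1=\sup\{t\ge0:\ r_i-t\langle v_i,q\rangle\in[0,2]\text{ for all }i\in S\}$.
>    - With $t=\min\{t_0,t_1\}$, update $\tau\leftarrow\tau+t$, $\ p\leftarrow p+t\mu$, $\ y\leftarrow y-tq$, and $r_i\leftarrow r_i-t\langle v_i,q\rangle$ for $i\in S$.
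>    - If $t_0\le t_1$, go to step 3.
>    - Otherwise choose an index $j$ whose constraint determines $t_1$. Remove it from $S$ permanently, and set $H\leftarrow H+Hv_jv_j^\top H/(1-\langle v_j,Hv_j\rangle)$.
> 3. Set $\theta_k=1/\max\{1,2p\}$, $\ v_k=\theta_ka$, $\ r_k=1-\theta_kp$ and $y_{k+1}=y$.
> 4. Add $k$ to $S$, and set $H\leftarrow H-Hv_kv_k^\top H/(1+\langle v_k,Hv_k\rangle)$.

**Proposition 3.3.** *Starting from $y_1=0$, $H=\mathrm{Id}$ and $S=\emptyset$, all calls are well defined and have the following properties.*

1. *The state is consistent at $\tau$ throughout step 2, and at $0$ after step 4. At insertion, $r_k\in[1/2,1]$.*
2. *$\|y_{k+1}-y_k\|\le1/2$.*
3. *Let $S_k$ be the free set at step 3 of call $k$. If $\theta_k<1$, then $\langle v_k,B_{S_k}^{-1}v_k\rangle\ge1$.*
4. *The first $K$ calls take at most $2K$ passes, $O(dK(d+K))$ operations and $O(d(d+K))$ stored numbers.*

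See Appendix B.2 for the proof.

### 3.3. The certificate

**Theorem 3.4.** *Suppose that $\|a_k\|\le A$ for $k\le K$. After $K$ calls, the weights $w_k=\theta_kr_k$ lie in $[0,2]$, with $w_K>0$. For every $u\in\mathbb R^d$,*
$$\sum_{k=1}^Kw_k\big(\langle a_k,y_k-u\rangle-1\big)\ \le\ \frac{\|u\|^2}2+d\log_2(4+A^2)-\frac K8 . \tag{3.5}$$

See Appendix B.3 for the proof.

**Remark 3.5.** The theorem does not require $a_k$ to separate $y_k$ from a solution. Because the weights are at most $2$, the term $-K/8$ absorbs errors whose sum is a small multiple of $K$. This remains true although the weights depend on those errors.

## 4. A one-pass algorithm

### 4.1. Minibatch construction

Exp-concavity gives a one-sided bound on the error of a sampled linearization. It is a version of the central condition of [10]. Set
$$\beta:=\frac{\alpha}{2\ln(e+2\alpha GR)} .$$

**Lemma 4.1.** *For all $x,u\in X$,*
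$$\mathbb E\exp\Big(\beta\big[f(x)-f(u)-\langle g(x,Z),x-u\rangle\big]\Big)\le1 .$$

See Appendix C.1 for the proof.

Thus a batch of size $b$ rarely underestimates $f(x)-f(u)$ by much more than $1/(\beta b)$, even though its gradient error can have norm of order $G/\sqrt b$. We choose
$$K=\Big\lceil128\,d\log_2\Big(2+\frac{4GR}{\varepsilon}\Big)\Big\rceil,\quad b=\Big\lceil\frac{64}{\beta\varepsilon}\Big(1+\frac{\ln(1/\delta)}K\Big)\Big\rceil,\quad \kappa=\frac{2\varepsilon}{G^2},\quad \sigma=\frac{4R}{\sqrt K}. \tag{4.1}$$

### 4.2. Convergence analysis

**Theorem 4.2.** *With the parameters (4.1), Algorithm 1 returns an $\varepsilon$-solution with probability at least $1-\delta$. It uses*
$$Kb\le K+\frac{64\,(K+\ln(1/\delta))}{\beta\varepsilon}$$
*samples and subgradients, $K$ proximal calls, $O(dKb+dK^2)$ operations and $O(dK)$ stored numbers.*

See Appendix C.2 for the proof.

For fixed $\alpha$, $G$ and $R$, the term $dK^2$ dominates only at low accuracy. In that range, plain forward–backward splitting already meets the desired sample bound. Choosing between the two methods in advance gives the main result.

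**Theorem 4.3 (Linear time per sample).** *Let $0<\varepsilon\le GR$ and*
$$N:=\frac{d\ln(2+GR/\varepsilon)+\ln(1/\delta)}{\gamma\varepsilon}.$$
*There is a one-pass algorithm that returns an $\varepsilon$-solution of (P) with probability at least $1-\delta$. It uses $O(N)$ samples, $O(N)$ subgradient and proximal calls, and $O(dN)$ operations. The work can be scheduled so that each sample triggers $O(d)$ operations in the worst case, and at most one call of each kind.*

See Appendix C.3 for the proof.

**Remark 4.4.** In Example 1.3, the proximal step is a projection onto a shifted simplex and costs $O(d\log d)$. Theorem 4.2 therefore solves that problem with $\widetilde O(d/\varepsilon)$ samples and $\widetilde O(d^2/\varepsilon+d^3)$ operations. No lower bound on the entries of $z$ is required.

## 5. A multi-pass algorithm with optimal sample size

### 5.1. The empirical problem

Draw $Z_1,\dots,Z_n$, and let $F_n=\frac1n\sum_i\ell(\cdot,Z_i)+h$.

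**Proposition 5.1.** *Let $n\ge2^{12}(d+\ln(4/\delta))/(\gamma\varepsilon)$. With probability at least $1-\delta/2$, every $x$ satisfying $F_n(x)\le\min F_n+\varepsilon/4$ is an $\varepsilon$-solution of (P).*

See Appendix D.1 for the proof.

### 5.2. Convergence analysis

The empirical problem is itself an instance of (P), for the uniform distribution on the stored samples.

**Theorem 5.2.** *Let $0<\varepsilon\le GR$, and let $N$ be as in Theorem 4.3. If samples can be stored and drawn uniformly at unit cost, an $\varepsilon$-solution can be found with probability at least $1-\delta$ from*
$$O\!\left(\frac{d+\ln(1/\delta)}{\gamma\varepsilon}\right)$$
*samples, using $O(N)$ subgradient and proximal calls and $O(dN)$ operations.*

See Appendix D.2 for the proof.

## 6. Comparisons

Table 1 takes $\alpha,G,R,\delta$ fixed, $h$ the indicator of a ball, and $\varepsilon\le1/d$. Operation counts use ordinary matrix multiplication.

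| Method | Samples | Total operations |
|---|---|---|
| Stochastic gradient descent | $O(1/\varepsilon^2)$ | $O(d/\varepsilon^2)$ |
| Online Newton step [13, 15] | $\widetilde O(d/\varepsilon)$ | $\widetilde O(d^4/\varepsilon)$ |
| Online quasi-Newton steps [22], LightONS [27] | $\widetilde O(d/\varepsilon)$ | $\widetilde O(d^3/\varepsilon)$ |
| **Theorem 4.3** (one pass) | $O((d/\varepsilon)\log(1/\varepsilon))$ | $O((d^2/\varepsilon)\log(1/\varepsilon))$ |
| **Theorem 5.2** (sample reuse) | $O(d/\varepsilon)$ | $O((d^2/\varepsilon)\log(1/\varepsilon))$ |

*Table 1. Guarantees for general Lipschitz exp-concave losses.*

Already for least squares with unit bounds on the data and the predictor, every estimator based on $n$ samples has worst-case expected excess risk $\Omega(\min\{d/n,n^{-1/2}\})$ [26]. The sample size in Theorem 5.2 matches this rate. Our operation counts are within one logarithm of the cost of reading that many dense samples.

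## 7. Conclusions

The fast statistical rate for exp-concave losses is attainable at the per-sample cost of stochastic gradient descent. Two facts make this possible. Batches of order $1/\varepsilon$ give sufficiently accurate one-sided information, and path following by rank-one updates combines $\widetilde O(d)$ such batches into a certificate at low cost.

We do not know whether the remaining logarithm in the running time is necessary. The argument uses independent samples and makes no claim about adversarial regret. We have not optimized constants, analyzed rounding errors or run numerical experiments.

## Appendix A. Elements from convex analysis and probability

**Lemma A.1.** *Let $\varphi$ be $\alpha$-exp-concave on $X$, and let $g$ be a subgradient of $\varphi$ at $x$ relative to $X$. For every $u\in X$,*
$$e^{\alpha(\varphi(x)-\varphi(u))}\le1+\alpha\langle g,x-u\rangle .$$
*The same holds with any $\alpha'\in(0,\alpha]$ in place of $\alpha$.*

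*Proof.* For $t\in(0,1]$, concavity and the subgradient inequality give
$$1-t+te^{\alpha(\varphi(x)-\varphi(u))}\le e^{\alpha(\varphi(x)-\varphi(x+t(u-x)))}\le e^{\alpha t\langle g,x-u\rangle}.$$
Subtract $1$, divide by $t$ and let $t\downarrow0$. Finally, $\varphi$ is also $\alpha'$-exp-concave, since $s\mapsto s^{\alpha'/\alpha}$ is concave and increasing. ∎

The next two standard results are used only in Appendix D.

**Lemma A.2 (Subgradients of an expectation [5]).** *Let $\ell(\cdot,z)$ be convex and $G$-Lipschitz on $\mathbb R^d$ for each $z$, and let $\ell(x,Z)$ be integrable for each $x$. Every subgradient of $\mathbb E\ell(\cdot,Z)$ at $u$ equals $\mathbb Eg^\star(Z)$ for a measurable $g^\star$ with $g^\star(Z)\in\partial\ell(u,Z)$ almost surely.*

**Lemma A.3 (Bernstein's inequality [6, Theorem 2.10]).** *Write $\mathcal D\zeta=\mathbb E\zeta(Z)-\frac1n\sum_i\zeta(Z_i)$. If $|\zeta|\le M$ and $\mathbb E\zeta^2\le W$, then for every $s>0$,*
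$$\mathbb P\Big(|\mathcal D\zeta|>\sqrt{2Ws/n}+Ms/n\Big)\le2e^{-s}.$$

We also use the volume bound for nets: in any norm on $\mathbb R^d$, a ball of radius $R$ contains at most $(1+2R/\eta)^d$ points with pairwise distances greater than $\eta$.

## Appendix B. Proofs of Section 3

### B.1. Proof of Lemma 3.1

Let $N_Q$ denote the normal cone. A vector $r$ is the stated proximal point if and only if $c-\tau Ua-Vr\in N_Q(r)$. With $y=-\tau a-U^\top r$, this reads $c+Uy-r\in N_Q(r)$, that is, $r=\operatorname{proj}_Q(c+Uy)$. Solutions of (3.1) therefore correspond bijectively to proximal points, and there is exactly one proximal point. ∎

### B.2. Proof of Proposition 3.3

*Well-definedness and item 1.* We argue by induction, starting from the initial state, which is consistent at $0$.

Each pass begins with $\tau<\chi(p)$. This holds for $\tau=p=0$, and it is preserved when $t=t_1<t_0$. Since $\mu\ge0$, the function $t\mapsto\tau+t-\chi(p+t\mu)$ is continuous, strictly increasing and unbounded above. Hence $t_0>0$ exists and is unique.

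During a pass, the left side of (3.2) changes by
$$t\Big(-q+a-\sum_{i\in S}v_i\langle v_i,q\rangle\Big)=t(a-B_Sq)=0.$$
The equalities in (3.3) are preserved, as is the identity $p=\langle a,y_k-y\rangle$. The bounds in (3.3) hold because $t\le t_1$.

A removed index has $r_j\in\{0,2\}$. Since $B_S-v_jv_j^\top\succeq\mathrm{Id}$, we have $1-\langle v_j,Hv_j\rangle>0$. Both updates of $H$ are then instances of the Sherman–Morrison formula. Every non-final pass removes an index, so the loop ends.

At step 3 we have $\tau=\chi(p)$, and there are two cases:

- If $p\le1/2$, then $\theta_k=1$ and $r_k=1-p=\tau$.
- If $p>1/2$, then $\theta_k=1/(2p)$, $r_k=1/2$ and $\tau=\theta_k/2$.

In both cases $r_k\in[1/2,1]$ and $r_kv_k=\tau a$. Moreover, $r_k=1+\langle v_k,y-y_k\rangle$. The enlarged state is therefore consistent at $0$.

*Item 2.* Since $0\prec H\preceq\mathrm{Id}$, we have $\|q\|^2\le\mu$. Summing over the passes of one call and applying Cauchy–Schwarz,
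$$\|y_{k+1}-y_k\|\le\sum t\sqrt\mu\le\Big(\sum t\Big)^{1/2}\Big(\sum t\mu\Big)^{1/2}=\sqrt{\tau p}=\sqrt{p\chi(p)}\le\tfrac12 .$$

*Item 3.* The set $S$ only shrinks during step 2, so every pass has $H\preceq B_{S_k}^{-1}$. Thus
$$p=\sum t\mu\le\tau\langle a,B_{S_k}^{-1}a\rangle .$$
If $\theta_k<1$, substituting $p=1/(2\theta_k)$ and $\tau=\theta_k/2$ gives the claim.

*Item 4.* There are $K$ final passes. Every other pass removes an index that never returns, so there are at most $K$ of those. A pass or an insertion costs $O(d^2+d|S|)$. We store $H$, together with $O(K)$ vectors and scalars. ∎

### B.3. Proof of Theorem 3.4

The bounds on the weights follow from Proposition 3.3(1) and $\theta_k\in(0,1]$. Consider the potential
$$\Psi=\frac{\|y\|^2}2+\sum_i\Big(r_i\langle v_i,y-y_i\rangle+r_i-\frac{r_i^2}2\Big),$$
where the sum includes all inserted indices, free or frozen. Initially $\Psi=0$.

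*Step 1: each call increases $\Psi$ by at least $1/8$.* Along a pass, differentiate with respect to $\tau$. By (3.2) and (3.3),
$$\dot\Psi=\Big\langle y+\sum_ir_iv_i,\ \dot y\Big\rangle+\sum_{i\in S}\dot r_i\big(\langle v_i,y-y_i\rangle+1-r_i\big)=\langle-\tau a,-q\rangle=\tau\mu\ge0 .$$
Freezing an index does not change $\Psi$. At insertion, $\langle v_k,y-y_k\rangle=r_k-1$, so the new summand equals $r_k^2/2\ge1/8$. Hence, after $K$ calls,
$$\Psi\ge K/8. \tag{B.1}$$

*Step 2: few shortened vectors remain free.* Let $J=\{j\in S:\theta_j<1\}$, where $S$ is the final free set. Removal is permanent, so for each $j\in J$ the set $J_j=\{i\in J:i<j\}$ is contained in $S_j$. By Proposition 3.3(3),
$$\frac{\det B_{J_j\cup\{j\}}}{\det B_{J_j}}=1+\langle v_j,B_{J_j}^{-1}v_j\rangle\ge1+\langle v_j,B_{S_j}^{-1}v_j\rangle\ge2 .$$
Therefore $\det B_J\ge2^{|J|}$. Also, $\operatorname{tr}B_J\le d+|J|A^2$. With $s=|J|/d$, the arithmetic–geometric mean inequality gives $2^s\le1+sA^2$.

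If $s\ge4$, then $1\le s\le2^{s/2}$, and so $2^{s/2}\le1+A^2$. If $s<4$, then $2^{s/2}<4$. In either case,
$$|J|\le2d\log_2(4+A^2). \tag{B.2}$$

*Step 3: an upper bound on $\Psi$.* At the end, $y=-\sum_ir_iv_i$. This point minimizes $u\mapsto\|u\|^2/2+\sum_ir_i\langle v_i,u\rangle$. Since $r_iv_i=w_ia_i$, for every $u$ we get
$$\Psi\le\frac{\|u\|^2}2+\sum_iw_i\langle a_i,u-y_i\rangle+\sum_ir_i\Big(1-\frac{r_i}2\Big).$$
A term of the last sum vanishes if $i$ is frozen, because then $r_i\in\{0,2\}$. It is at most $r_i=w_i$ if $i\in S\setminus J$, and at most $1/2$ if $i\in J$. That sum is thus at most $\sum_iw_i+|J|/2$. Combining this with (B.1) and (B.2) proves (3.5). ∎

## Appendix C. Proofs of Section 4

### C.1. Proof of Lemma 4.1

Put $\lambda=\ln(e+2\alpha GR)\ge1$, $\eta=1/(2\lambda)$ and $M=e^\lambda-1\ge2\alpha GR$. We first show that
$$\psi(t):=1-\eta\ln(1+t)-e^{-\eta t}\ge0\qquad\text{for }-1<t\le M. \tag{C.1}$$

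The derivative $\psi'(t)=\eta\big(e^{-\eta t}-(1+t)^{-1}\big)$ has the sign of $\ln(1+t)-\eta t$. This last function is concave and vanishes at $0$ with positive slope. Hence $\psi$ decreases on $(-1,0]$, while on $[0,\infty)$ it first increases and then decreases. It suffices to check the points $0$ and $M$. We have $\psi(0)=0$ and, because $(e^\lambda-1)/\lambda$ is increasing,
$$\psi(M)=\tfrac12-\exp\Big(-\frac{e^\lambda-1}{2\lambda}\Big)\ge\tfrac12-e^{-(e-1)/2}>0 .$$

Now let $Y=\alpha\langle g(x,Z),x-u\rangle\le M$. Lemma A.1 gives $Y>-1$ and $\ln(1+Y)\ge\alpha(\ell(x,Z)-\ell(u,Z))$. Since $\eta\alpha=\beta$, (C.1) yields
$$\mathbb Ee^{-\eta Y}\le1-\beta(f(x)-f(u))\le e^{-\beta(f(x)-f(u))}.$$
This is the assertion. ∎

### C.2. Proof of Theorem 4.2

*Step 1: the size of $a_k$.* Let $\rho=GR/\varepsilon$. Proposition 3.3(2) holds for arbitrary inputs, and gives $\|\sigma y_k\|\le\sigma K/2=2R\sqrt K$. Hence $\|s_k\|\le3R\sqrt K/\kappa$, and
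$$\|a_k\|\le\frac{8R}{\varepsilon\sqrt K}\Big(G+\frac{3RG^2\sqrt K}{2\varepsilon}\Big)\le A:=8\rho+12\rho^2 .$$
We have $4+A^2\le(2+A)^2\le(2+4\rho)^4$, so $d\log_2(4+A^2)\le K/32$. Also, $\|x^\star/\sigma\|^2/2\le K/32$. Theorem 3.4 with $u=x^\star/\sigma$ therefore gives
$$\sum_kw_k\big(\langle a_k,y_k-x^\star/\sigma\rangle-1\big)\le-K/16 . \tag{C.2}$$

*Step 2: from the certificate to objective values.* Define
$$\Delta_k=F(x_k)-F(x^\star),\qquad \xi_k=f(x_k)-f(x^\star)-\langle g_k,x_k-x^\star\rangle .$$
Use $\sigma y_k=x_k+\kappa s_k$, $\ s_k\in\partial h(x_k)$ and $\langle g_k+s_k,s_k\rangle\ge-\|g_k\|^2/4$ to obtain
$$\langle g_k+s_k,\sigma y_k-x^\star\rangle\ge\langle g_k,x_k-x^\star\rangle+h(x_k)-h(x^\star)-\frac{\kappa G^2}4=\Delta_k-\xi_k-\frac\varepsilon2 .$$
Consequently,
$$\langle a_k,y_k-x^\star/\sigma\rangle-1\ge\frac2\varepsilon(\Delta_k-\xi_k-\varepsilon).$$
Insert this into (C.2) and use $0\le w_k\le2$. For every realization of the samples,
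$$\sum_kw_k(\Delta_k-\varepsilon)\le2\sum_k(\xi_k)_+-\frac{\varepsilon K}{32}. \tag{C.3}$$

*Step 3: the noise.* The point $x_k$ is determined by the preceding batches. Conditionally on them, $b\xi_k$ is a sum of $b$ independent variables, each covered by Lemma 4.1. Thus $\mathbb E[e^{b\beta\xi_k}\mid\text{past}]\le1$.

Since $e^{t_+}\le1+e^t$, successive conditioning gives $\mathbb E\exp\big(b\beta\sum_k(\xi_k)_+\big)\le2^K$. By Markov's inequality and (4.1),
$$\mathbb P\Big(\sum_k(\xi_k)_+>\frac{\varepsilon K}{64}\Big)\le2^Ke^{-b\beta\varepsilon K/64}\le2^Ke^{-K}\delta\le\delta .$$
Outside this event, the right side of (C.3) is nonpositive. As $\sum_kw_k>0$, convexity gives $F(\bar x)-F(x^\star)\le\varepsilon$.

*Step 4: the cost.* Accumulating the batches takes $O(dKb)$ operations. Since $K\ge d$, Proposition 3.3(4) bounds the remaining work by $O(dK^2)$ and the storage by $O(dK)$. ∎

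### C.3. Proof of Theorem 4.3

The losses are $\gamma$-exp-concave, so we may replace $\alpha$ by $\gamma$. Then $\gamma/3\le\beta\le\gamma/2$, and $\gamma\varepsilon\le1/2$. With $K$ and $b$ from (4.1), both $Kb$ and $K/(\gamma\varepsilon)$ are $O(N)$.

*Case $K\le1/(\gamma\varepsilon)$.* Here $K^2=O(N)$, and Theorem 4.2 gives the stated totals.

To obtain the worst-case schedule, execute the work between batches in portions of $O(d)$ operations, one portion per arriving sample. Discard the samples that arrive during this work. Only $O(K^2)=O(N)$ samples are discarded. Whether a sample is kept depends only on earlier samples, so the kept ones remain independent with the law of $Z$.

*Case $K>1/(\gamma\varepsilon)$.* Now $(GR/\varepsilon)^2\le(\gamma\varepsilon)^{-2}\le K/(\gamma\varepsilon)$, and hence
$$T:=\Big\lceil\Big(\frac{GR}\varepsilon\Big)^2+\frac{2\ln(1/\delta)}{\beta\varepsilon}\Big\rceil=O(N).$$
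Set $\kappa=\varepsilon/G^2$ and $y_1=0$, and run $T$ steps of
$$x_k=\operatorname{prox}_{\kappa h}(y_k),\qquad g_k=g(x_k,Z_k),\qquad y_{k+1}=x_k-\kappa g_k .$$
Each step takes $O(d)$ operations. Since $(y_k-x_k)/\kappa\in\partial h(x_k)$,
$$\|x_k-x^\star\|^2\le\|y_k-x^\star\|^2-2\kappa\big(h(x_k)-h(x^\star)\big).$$
Define $\Delta_k$ and $\xi_k$ as in Appendix C.2. Expanding $\|y_{k+1}-x^\star\|^2$ then gives
$$2\kappa(\Delta_k-\xi_k)\le\|y_k-x^\star\|^2-\|y_{k+1}-x^\star\|^2+\kappa^2G^2 .$$
By Lemma 4.1, successive conditioning and Markov's inequality, $\sum_k\xi_k\le\ln(1/\delta)/\beta$ with probability at least $1-\delta$. On this event,
$$\frac1T\sum_k\Delta_k\le\frac{R^2}{2\kappa T}+\frac{\kappa G^2}2+\frac{\ln(1/\delta)}{\beta T}\le\varepsilon .$$
By convexity, the average of the points $x_k$ is an $\varepsilon$-solution. ∎

## Appendix D. Proofs of Section 5

### D.1. Proof of Proposition 5.1

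Put $t=d+\ln(4/\delta)$, $\ \nu=t/(n\gamma\varepsilon)\le2^{-12}$, and $L=\{x:F(x)\le F(x^\star)+\varepsilon\}$. We use the notation $\mathcal D$ of Lemma A.3.

*Step 1: splitting the loss.* Extend each loss to $\mathbb R^d$ by
$$x\mapsto\inf_{x'\in X}\ \ell(x',z)+G\|x-x'\| .$$
The extension is convex and $G$-Lipschitz, and agrees with $\ell$ on $X$. It is measurable in $z$, since the infimum may be taken over a countable dense subset of $X$.

Optimality gives $0\in\partial f(x^\star)+\partial h(x^\star)$. By Lemma A.2, there is a selection $g^\star(z)\in\partial\ell(x^\star,z)$ with $\|g^\star\|\le G$ and $-\mathbb Eg^\star(Z)\in\partial h(x^\star)$. For $x\in X$, define
$$D_x(z)=\ell(x,z)-\ell(x^\star,z)-\langle g^\star(z),x-x^\star\rangle .$$
This function is $2G$-Lipschitz in $x$, and $\mathbb ED_x\le F(x)-F(x^\star)$.

Apply Lemma A.1 at $x^\star$ with parameter $\gamma$. Since $\gamma|\langle g^\star,x-x^\star\rangle|\le1$, and $\ln(1+s)\le s-s^2/4$ on $(-1,1]$, we get
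$$D_x\ge\frac\gamma4\langle g^\star,x-x^\star\rangle^2\ge0 .$$
In particular, for $x\in L$,
$$\mathbb ED_x\le\varepsilon,\qquad \mathbb E\langle g^\star,x-x^\star\rangle^2\le4\varepsilon/\gamma . \tag{D.1}$$

*Step 2: the linear part.* The set
$$C=\{v:\ \|v\|\le2R,\ \mathbb E\langle g^\star,v\rangle^2\le4\varepsilon/\gamma\}$$
is the unit ball of a norm, and it contains $L-x^\star$. Choose a $1/2$-net of $C$ in that norm, with at most $5^d$ points. The supremum over $C$ of the absolute value of a linear functional is at most twice its maximum over the net.

Apply Lemma A.3 at the net points with $M=1/\gamma$, $W=4\varepsilon/\gamma$ and $s=2t$. We obtain
$$\sup_{x\in L}|\mathcal D\langle g^\star,x-x^\star\rangle|\le\varepsilon(8\sqrt\nu+4\nu), \tag{D.2}$$
except with probability at most $2\cdot5^de^{-2t}\le\delta^2/8$.

*Step 3: the remainder.* Let $L_0=\{x^\star\}$. For $j\ge1$, let $L_j$ be a maximal subset of $L$ with Euclidean pairwise distances greater than $2^{1-j}R$. Then $|L_j|\le(1+2^j)^d\le e^{(j+1)d}$.

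Assign to each $x\in L_j$ a parent $x'\in L_{j-1}$ with $\|x-x'\|\le2^{2-j}R$. The increment $\zeta=D_x-D_{x'}$ satisfies
$$|\zeta|\le M_j:=2^{2-j}/\gamma,\qquad \mathbb E\zeta^2\le M_j\,\mathbb E(D_x+D_{x'})\le2\varepsilon M_j .$$
The second bound uses $D_x,D_{x'}\ge0$ and (D.1).

Put $c_j=(j+1)2^{-j}$. Lemma A.3 with $s=(j+1)t$ gives
$$|\mathcal D\zeta|\le4\varepsilon\big(\sqrt{c_j\nu}+c_j\nu\big)$$
simultaneously for all these increments, except with probability at most $\sum_{j\ge1}2(\delta/4)^{j+1}\le\delta^2/6$.

We have $D_{x^\star}=0$, $\ \sum_{j\ge1}c_j=3$ and $\sum_{j\ge1}\sqrt{c_j}<5$. Summing along chains of parents bounds $|\mathcal DD_x|$ on $\bigcup_jL_j$. This union is dense in $L$, so by continuity
$$\sup_{x\in L}|\mathcal DD_x|\le\varepsilon(20\sqrt\nu+12\nu). \tag{D.3}$$

*Step 4: conclusion.* With probability at least $1-\delta/2$, both (D.2) and (D.3) hold. Since $28\sqrt\nu+16\nu<1/2$, we then have
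$$F_n(x)-F_n(x^\star)\ge F(x)-F(x^\star)-\varepsilon/2\qquad\text{for all }x\in L.$$

Let $x\in X\setminus L$. The function $F$ is finite, convex and lsc on the segment $[x^\star,x]$, and hence continuous there. Some point $x'$ of the segment therefore has $F(x')=F(x^\star)+\varepsilon$, which gives $F_n(x')-F_n(x^\star)\ge\varepsilon/2$. By convexity, $F_n(x)-F_n(x^\star)\ge\varepsilon/2$ as well. Thus $F_n(x)>\min F_n+\varepsilon/4$. ∎

### D.2. Proof of Theorem 5.2

Draw $n=\lceil2^{12}(d+\ln(4/\delta))/(\gamma\varepsilon)\rceil$ samples. Conditionally on them, the uniform distribution on $Z_1,\dots,Z_n$ defines an instance of (P) with objective $F_n$ and the same $\alpha$, $G$ and $R$.

Apply Theorem 4.3 to this instance with accuracy $\varepsilon/4$ and failure probability $\delta/2$, sampling with replacement. This takes $O(N)$ calls and $O(dN)$ operations. By Proposition 5.1 and a union bound, the output is an $\varepsilon$-solution of (P) with probability at least $1-\delta$. ∎
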